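\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\qq}{\mathbb Q}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\db}{\bar\partial}
\newcommand{\wh}{\widehat}
\newcommand{\wi}{\widetilde}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\OS}{OS}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Novikov homology and jump loci of matroids]
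{Novikov homology, jump loci and\\ K\"ahler identities for matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a matroid and $O(M)$ its projective Orlik--Solomon algebra
over $\cc$. Multiplication by an element $\alpha$ of degree one turns
$O(M)$ into a complex, whose jump loci are the resonance varieties of $M$.
We prove that for every matroid, realizable or not, and in every degree,
these varieties are finite unions of rational linear subspaces. In fact
the Betti numbers of the complex depend only on the set of connected flats
on which $\alpha$ sums to zero. Linearity persists, with affine subspaces,
for coefficients in any finite-dimensional representation of the holonomy
Lie algebra, and it holds also for the embedded components.

To a real $\alpha$ we attach a combinatorial Novikov complex, built from
the flats on which $\alpha$ is negative. We show that its cohomology does
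not change when it is twisted by $\alpha$. This gives a Hodge decomposition
of the above Betti numbers and a bound for the length of Massey products.
The proof rests on K\"ahler identities, which we derive from the
Hodge--Riemann relations of Adiprasito, Huh and Katz.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $M$ be a matroid without loops on a finite set $E$, and let $O(M)$ be
its projective Orlik--Solomon algebra over $\cc$. Each vector $\alpha$ of
the space
$$
V=\Big\{\alpha\in\cc^E \ \Big|\ \sum_{i\in E}\alpha_i=0\Big\}
$$
determines an element $\omega_\alpha\in O^1(M)$ of square zero. Put
$$
b_k(\alpha)=\dim H^k\big(O(M),\omega_\alpha\big),\qquad
\RR^k_s(M)=\{\alpha\in V\mid b_k(\alpha)\geq s\}.
$$
The jump loci $\RR^k_s(M)$ are the \emph{resonance varieties} of $M$,
introduced by M.~Falk \cite{Falk97}.

Suppose that $M$ is the matroid of a complex projective hyperplane
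arrangement with complement $X$, so that $O(M)=H^*(X,\cc)$. Then the
resonance varieties are finite unions of rational linear subspaces. This
was proved by D.~Cohen and A.~Suciu \cite{CS} in degree one, and by
D.~Cohen and P.~Orlik \cite{CO} and A.~Libgober \cite{Lib} in all degrees.
The work of T.~Kohno and A.~Pajitnov \cite{KP} explains it in terms of
Novikov theory. As $X$ is formal, their spectral sequence of Massey products
degenerates. So $b_k(\alpha)$ is the Betti number of $X$ at a generic point
of the curve of local systems $\exp(t\alpha)$, which for real $\alpha$ is
the Novikov Betti number, and these numbers can jump only along rational
subspaces.

All these proofs pass through the local systems on $X$. But almost all
matroids are not realizable over any field \cite{Nelson}, and one is led to
ask whether linearity is a property of the algebra $O(M)$ itself. In degree
one it is, by a theorem of A.~Libgober and S.~Yuzvinsky \cite{LY} based on
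the classification of generalized Cartan matrices. Over fields of positive
characteristic it fails already in degree one \cite{Falk07}. For
non-realizable matroids in characteristic zero and degree $k\geq2$ the
question has, as far as we know, remained open; see G.~Denham \cite{Denham}
for the background and \cite{DU} for recent computations.

We settle this question. For $F\subset E$ write
$\alpha_F=\sum_{i\in F}\alpha_i$. Our main result
(\S\ref{s:jump}, Theorem \ref{t:linear}) is the following.

\smallskip
\emph{For every matroid $M$ and every $k$, the number $b_k(\alpha)$ depends
only on the set of connected flats $C$ with $\alpha_C=0$. Hence every
irreducible component of every $\RR^k_s(M)$ is a linear subspace, defined by
equations of the form $\alpha_C=0$.}
\smallskip

We prove it with twisted coefficients. Let $\rho$ be any finite-dimensional
representation of the holonomy Lie algebra of $M$; no semi-simplicity is
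required. Then the jump loci of the family $\rho+\alpha$ are unions of affine
subspaces, given by equations $\alpha_C=-\lambda$ in which $\lambda$ is an
eigenvalue of the residue $\rho_C$. The same is true of all the associated
varieties, embedded ones included, of the cohomology and homology modules of
the universal family (Theorem \ref{t:primes}).

The main tool is a substitute for the Novikov complex
(\S\ref{s:novikov}). For a real vector $\beta\in V$ it is the complex
$$
\NN(\beta)=\Big\{\,O(M)\longrightarrow\bigoplus_{\beta_F<0}O(M_F)
\longrightarrow\bigoplus_{\substack{F<F'\\ \beta_F,\beta_{F'}<0}}
O(M_{F,F'})\longrightarrow\cdots\Big\},
$$
where $M_\tau$ is the direct sum of the minors defined by a chain of flats
$\tau$. It depends only on the signs of the numbers $\beta_F$. The central
fact is that \emph{its cohomology does not change when the coefficients are
deformed in the direction of $\beta$} (\S\ref{s:compare},
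Theorem \ref{t:invariance}). Besides linearity, this gives a Hodge
decomposition
$$
b_k(\beta)=\sum_{p+q=k}h^{p,q}(\beta),
$$
in which $h^{p,q}(\beta)$ is the $q$-th Betti number of the part of
$\NN(\beta)$ of Orlik--Solomon degree $p$ (\S\ref{s:hodge}). It also gives
a bound for the length of the Massey products in the spectral sequence
of \cite{KP}, valid for all matroids (\S\ref{s:massey}).

The invariance theorem is deduced from K\"ahler identities
(\S\ref{s:kaehler}). We work in the Leray model of $O(M)$, which is a direct
sum of Chow rings, and divide its Gysin and restriction maps between two
operators $\partial$ and $\db$ according to the sign of $\beta_F$. With a
metric weighted by the numbers $|\beta_F|$, these operators satisfy the same
commutation relations as on a compact K\"ahler manifold. We use two
substantial results without proof, both stated in \S\ref{s:leray}: the
Hodge--Riemann relations of K.~Adiprasito, J.~Huh and E.~Katz \cite{AHK},
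and the theorem of C.~Bibby, G.~Denham and E.~Feichtner \cite{BDF} on the
Leray model.

Several of the ideas have antecedents. For a realizable matroid with trivial
coefficients, the dependence of $b_k$ on the signs of the $\beta_F$ alone,
and a decomposition of the above kind, can be extracted from the Hodge theory
of unitary local systems \cite{Tim}, \cite{Budur}. The structure theorem for
twisted jump loci of algebraic varieties is due to N.~Budur and B.~Wang
\cite{BW}. Complexes that mix Gysin and restriction maps appear in
C.~Dupont's work on bi-arrangements \cite{Dupont}. The use of
$\mathfrak{sl}_2$ to construct a Laplacian on such a complex comes from the
theory of polarized Hodge--Lefschetz modules of P.~Deligne and M.~Saito, see
\cite{GNA}; it was brought to tropical geometry by O.~Amini and M.~Piquerez
\cite{AP}. The passage to the subcomplex $\Ker\partial$ is taken from
\cite{DGMS}. The homology of a Bergman fan cut by a generic half-space was
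studied by K.~Adiprasito and A.~Bj\"orner \cite{AB}, who proved vanishing
theorems. Our concern is with the non-generic half-spaces, where resonance
occurs.

\section{Orlik--Solomon algebras and their deformations}\label{s:os}

Throughout the paper $M$ is a loopless matroid of rank $n+1\geq1$ on $E$.
A flat is \emph{proper} if it differs from $\varnothing$ and $E$. The letters
$F,F',C$ always denote proper flats. A flat $C$ is \emph{connected} if the
restriction $M|C$ is connected. A \emph{chain} is a totally ordered set of
proper flats, possibly empty.

The Orlik--Solomon algebra $\OS(M)$ is the exterior algebra over $\cc$ on
generators $\omega_i$, $i\in E$, modulo the elements
$\sum_j(-1)^j\omega_{i_1}\cdots\wh\omega_{i_j}\cdots\omega_{i_r}$, where
$\{i_1,\dots,i_r\}$ is dependent. The projective algebra $O(M)$ is the
subalgebra generated by the elements
$$
\omega_\alpha=\sum_i\alpha_i\omega_i,\qquad \alpha\in V.
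$$
We recall from \cite{OT} that $\OS(M)=O(M)\otimes\bigwedge(\omega_a)$ for any
$a\in E$, and that $\OS$ takes direct sums of matroids to tensor products.

\begin{defi}\label{d:connection}
Let $W$ be a complex vector space, of any dimension. A \emph{flat connection}
on $W$ is a family $\rho=(\rho_i)_{i\in E}$ of endomorphisms of $W$ such that
$\sum_i\rho_i=0$ and the element
$$
\omega_\rho=\sum_i\omega_i\otimes\rho_i\in O^1(M)\otimes\End W
$$
has square zero. The \emph{residue} of $\rho$ at $F$ is
$\rho_F=\sum_{i\in F}\rho_i$. If $\dim W<\infty$ we put
$$
b_k(\rho)=\dim H^k\big(O(M)\otimes W,\ \omega_\rho\big).
$$
\end{defi}

For a simple matroid the condition $\omega_\rho^2=0$ says that $\rho_i$
commutes with $\sum_{j\in Y}\rho_j$ for every flat $Y\ni i$ of rank two. Thus
flat connections are the representations of the holonomy Lie algebra
\cite{Kohno}. The flat connections on $\cc$ are the vectors of $V$.

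If $\alpha\in V$ and $t\in\End W$ commutes with all $\rho_i$, then
$\rho+t\alpha=(\rho_i+\alpha_it)_{i\in E}$ is again a flat connection. For
$t=\Id$ we write $\rho+\alpha$.

\begin{lemm}\label{l:homotopy}
Let $M'$ be a loopless matroid on $E$, let $C\subset E$ be a connected
component of $M'$, and let $\rho$ be a flat connection for $M'$. Then
$\rho_C$ commutes with $\omega_\rho$ and acts by zero on
$H^*(O(M')\otimes W,\omega_\rho)$.
\end{lemm}

\begin{proof}
We have $\OS(M')=\OS(M'|C)\otimes\OS(M'|E\setminus C)$. So there is a
derivation $\iota$ of degree $-1$ with $\iota\omega_i=1$ for $i\in C$ and
$\iota\omega_i=0$ otherwise. It preserves $O(M')$, and
$\iota\,\omega_\rho+\omega_\rho\,\iota=\rho_C$. Both assertions follow, since
$\omega_\rho^2=0$.
\end{proof}

We shall often use the fact that a map of finitely filtered complexes is a
quasi-isomorphism if it is one on the associated graded complexes.

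\section{The Leray model}\label{s:leray}

Consider the free graded-commutative algebra on generators $x_F$ of degree
$2$ and $e_F$ of degree $1$. The \emph{support} of a monomial is the set of
flats that occur in it as indices. For $\alpha\in V$ put
$$
x(\alpha)=\sum_F\alpha_Fx_F,\qquad e(\alpha)=\sum_F\alpha_Fe_F.
$$

\begin{defi}
The \emph{Leray model} $B=B(M)$ is the quotient of this algebra by the
elements $x(\alpha)$, $\alpha\in V$, and by the monomials whose support is
not a chain. Its differential is the derivation $d$ with $de_F=x_F$ and
$dx_F=0$.
\end{defi}

\begin{theo}[C.~Bibby, G.~Denham, E.~Feichtner \cite{BDF}]\label{t:bdf}
For every loopless matroid, the rule $\omega_\alpha\mapsto e(\alpha)$ defines
a homomorphism of algebras $O(M)\to B$, and this homomorphism induces an
isomorphism $O(M)\approx H^*(B,d)$.
\end{theo}

This is the projective form of their theorem, for the maximal building set.
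It is also the tropical Deligne resolution of \cite{AP} for the Bergman fan.

Let $\tau=\{F_1<\dots<F_m\}$ be a chain, and put $F_0=\varnothing$,
$F_{m+1}=E$. For $0\leq i\leq m$ let $M_i$ be the loopless matroid
$(M|F_{i+1})/F_i$ on $E_i=F_{i+1}\setminus F_i$. Put
$$
M_\tau=M_0\oplus\dots\oplus M_m;
$$
this is a matroid on $E$. Let $B(\tau)$ be the quotient of $B$ by all $x_F$
and $e_F$ such that $\tau\cup\{F\}$ is not a chain. Let $A_\tau$ be the
quotient of $B(\tau)$ by all the remaining $e_F$. We grade $A_\tau$ by the
degree in the variables $x_F$. The ring $A_\varnothing=A(M)$ is the Chow ring
of $M$. Sorting the monomials by their exterior part, we get
\begin{equation}\label{f:sum}
B=\bigoplus_\sigma A_\sigma\, e_\sigma,\qquad
e_\sigma=\prod_{F\in\sigma}e_F,
\end{equation}
where $\sigma$ runs over all chains.

\begin{lemm}\label{l:local}
The rule $\omega_\alpha\mapsto e(\alpha)$ defines a quasi-isomorphism of
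algebras $(O(M_\tau),0)\to(B(\tau),d)$. Moreover
$A_\tau\approx\bigotimes_iA(M_i)$.
\end{lemm}

\begin{proof}
Choose $a_i\in E_i$. For $1\leq i\leq m$ let $u_i\in V$ have coordinate $1$
at $a_{i-1}$, coordinate $-1$ at $a_i$, and no other non-zero coordinates.
Then $(u_i)_{F_j}=\delta_{ij}$. The space $V$ is the direct sum of the lines
$\cc u_i$ and of the subspaces $V_i$ of vectors supported on $E_i$.

The generators of $B(\tau)$ are indexed by $F_1,\dots,F_m$ and by the flats
lying strictly between some $F_i$ and $F_{i+1}$, that is, by the proper flats
of the $M_i$. Use the relation $x(u_i)=0$ to eliminate $x_{F_i}$, and replace
the generator $e_{F_i}$ by the cocycle $e(u_i)$. The remaining relations are
the $x(\alpha)$ with $\alpha\in V_i$, and the products of generators indexed
by incomparable flats of the same $M_i$. Hence
$$
B(\tau)\approx\bigotimes_iB(M_i)\otimes\bigwedge\big(e(u_1),\dots,e(u_m)\big)
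$$
as differential algebras, and $A_\tau\approx\bigotimes_iA(M_i)$. By
\S\ref{s:os} we also have
$O(M_\tau)=\bigotimes_iO(M_i)\otimes\bigwedge(\omega_{u_1},\dots,\omega_{u_m})$.
Now apply Theorem \ref{t:bdf} to each $M_i$.
\end{proof}

In particular $O(M_\tau)$ is the subalgebra of $B(\tau)$ generated by the
$e(\alpha)$. So for $\tau\subset\tau'$ there is a \emph{restriction
homomorphism} $O(M_\tau)\to O(M_{\tau'})$ sending $\omega_\alpha$ to
$\omega_\alpha$. It follows that a flat connection for $M$ is a flat
connection for every $M_\tau$.

All these algebras are defined over $\rr$. Until the end of
\S\ref{s:kaehler} we work with their real forms. Let
$\deg:A^n(M)\to\rr$ be the linear form equal to $1$ on
$x_\sigma=\prod_{F\in\sigma}x_F$ for every maximal chain $\sigma$. For any
chain $\sigma$ put
$$
n_\sigma=n-|\sigma|,\qquad
\deg_\sigma(a)=\deg(x_\sigma a)\quad(a\in A_\sigma^{n_\sigma}),
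$$
and extend $\deg_\sigma$ by zero to the other degrees. Finally let
$$
\ell=\sum_F|F|\cdot|E\setminus F|\ x_F .
$$

\begin{theo}[K.~Adiprasito, J.~Huh, E.~Katz \cite{AHK}]\label{t:ahk}
Let $\sigma$ be a chain. Then $A^j_\sigma=0$ for $j>n_\sigma$, and for
$j\leq n_\sigma/2$ the following holds.
\begin{enumerate}
\item Multiplication by $\ell^{\,n_\sigma-2j}$ is a bijection
$A^j_\sigma\to A_\sigma^{n_\sigma-j}$.
\item If $a\in A^j_\sigma$ is non-zero and primitive, that is,
$\ell^{\,n_\sigma-2j+1}a=0$, then
$$
(-1)^j\deg_\sigma\big(\ell^{\,n_\sigma-2j}a^2\big)>0.
$$
\end{enumerate}
\end{theo}

For $\sigma=\varnothing$ this is the main theorem of \cite{AHK}, applied to
the strictly submodular function $|F|\cdot|E\setminus F|$. For general
$\sigma$, the isomorphism of Lemma \ref{l:local} carries $\ell$ to the sum of
the corresponding classes of the $M_i$: subtract $x(\alpha)$, where $\alpha$
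is constant on each $E_i$ and $\alpha_{F_i}=|F_i|\cdot|E\setminus F_i|$.
Properties (1) and (2) pass to tensor products. In the language of
\cite{ADH}, the theorem says that Bergman fans are Lefschetz fans.

\section{K\"ahler identities}\label{s:kaehler}

Define operators of degree one on $B$ by
$$
R_F=e_F\cdot\ ,\qquad G_F=x_F\frac{\partial}{\partial e_F}.
$$
They are well defined because they do not shrink the support of a monomial.
We have $d=\sum_FG_F$. All these operators anticommute and have square zero,
with the one exception
\begin{equation}\label{f:clifford}
G_FR_F+R_FG_F=x_F .
\end{equation}

Let $F\notin\sigma$, and suppose that $\tau=\sigma\cup\{F\}$ is a chain. Let
$r:A_\sigma\to A_\tau$ be the quotient map and $g:A_\tau\to A_\sigma$ the
multiplication by $x_F$. Then
\begin{equation}\label{f:projection}
\deg_\tau\big(r(a)\,b\big)=\deg_\sigma\big(a\,g(b)\big),
\end{equation}
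and
\begin{equation}\label{f:blocks}
R_F(a\,e_\sigma)=r(a)\,e_Fe_\sigma,\qquad
G_F(b\,e_Fe_\sigma)=g(b)\,e_\sigma .
\end{equation}
These are all the non-zero blocks of $R_F$ and $G_F$ in the decomposition
\eqref{f:sum}.

Let $L$ be the multiplication by $\ell$, and let $H$ act on $A^j_\sigma$ as
the scalar $2j-n_\sigma$. By Theorem \ref{t:ahk}(1) there is a unique operator
$\Lambda$ of degree $-1$ on $A_\sigma$ with $[L,\Lambda]=H$, and
$(L,H,\Lambda)$ is an $\mathfrak{sl}_2$-triple. Put
$w=\exp(L)\exp(-\Lambda)\exp(L)$. If $a$ is a lowest weight vector of weight
$-m$ in a finite-dimensional representation of $\mathfrak{sl}_2$, then
\begin{equation}\label{f:weyl}
w(L^ia)=(-1)^i\frac{i!}{(m-i)!}\,L^{m-i}a\qquad(0\leq i\leq m).
\end{equation}
Let $\varepsilon$ act on $A^j_\sigma$ by $(-1)^j$, and put
$$
(a,b)_\sigma=\deg_\sigma(a\cdot w\varepsilon b).
$$
The Lefschetz decomposition is orthogonal for this form. By \eqref{f:weyl}
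and Theorem \ref{t:ahk}(2), the form is symmetric and positive definite.

\begin{lemm}\label{l:adjoint}
With respect to these forms, $r^*=[\Lambda,g]$ and $g^*=-[\Lambda,r]$.
\end{lemm}

\begin{proof}
By \eqref{f:projection} we have $r^*=\varepsilon w^{-1}gw\varepsilon$ and
$g^*=\varepsilon w^{-1}rw\varepsilon$.

Let $T$ be $r$ or $g$. Then $[L,T]=0$ and $[H,T]=T$. So $T$ is a highest
weight vector of weight $1$ in the finite-dimensional representation
$\Hom(A_\sigma,A_\tau)$ or $\Hom(A_\tau,A_\sigma)$. The vector $[\Lambda,T]$
is then a lowest weight vector, and $[L,[\Lambda,T]]=T$. Formula
\eqref{f:weyl} with $m=1$ gives $w[\Lambda,T]w^{-1}=T$, that is,
$w^{-1}Tw=[\Lambda,T]$. It remains to observe that $[\Lambda,g]$ preserves
the degree $j$, while $[\Lambda,r]$ lowers it by one.
\end{proof}

Now fix a real vector $\beta\in V$. Divide the proper flats into three sets
$$
P=\{F\mid\beta_F>0\},\qquad N=\{F\mid\beta_F<0\},\qquad
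Z=\{F\mid\beta_F=0\},
$$
and put
\begin{equation}\label{f:operators}
\db=\sum_{F\in P}G_F+\sum_{F\in N}R_F,\qquad
\partial=\sum_{F\in P}\beta_FR_F+\sum_{F\in N}\beta_FG_F .
\end{equation}
By \eqref{f:clifford} we have
\begin{equation}\label{f:anti}
\partial^2=\db^{\,2}=0,\qquad \partial\db+\db\partial=x(\beta)=0 .
\end{equation}

Put $c_F=1/\beta_F$ for $F\in P$, $c_F=-\beta_F$ for $F\in N$, and $c_F=1$
for $F\in Z$. All these numbers are positive. Give $B$ the inner product for
which the sum \eqref{f:sum} is orthogonal and
$$
(a\,e_\sigma,\,b\,e_\sigma)=\Big(\prod_{F\in\sigma}c_F\Big)(a,b)_\sigma .
$$
Let $\Lambda$ act on $B$ summand by summand.

\begin{theo}\label{t:kaehler}
We have
$$
\db^{\,*}=-[\Lambda,\partial],\qquad \partial^*=[\Lambda,\db].
$$
Consequently $\partial\db^{\,*}+\db^{\,*}\partial=0$, and
$$
\db\db^{\,*}+\db^{\,*}\db=\partial\partial^*+\partial^*\partial .
$$
\end{theo}

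\begin{proof}
Lemma \ref{l:adjoint} and \eqref{f:blocks} give
$$
R_F^*=c_F[\Lambda,G_F],\qquad G_F^*=-c_F^{-1}[\Lambda,R_F].
$$
Therefore
\begin{align*}
\db^{\,*}&=-\Big[\Lambda,\ \sum_{F\in P}c_F^{-1}R_F-\sum_{F\in N}c_FG_F\Big]
=-[\Lambda,\partial],\\
\partial^*&=\Big[\Lambda,\ \sum_{F\in P}\beta_Fc_FG_F
-\sum_{F\in N}\beta_Fc_F^{-1}R_F\Big]=[\Lambda,\db].
\end{align*}
The last two assertions are obtained by taking the commutator of $\Lambda$
with the relations $\partial^2=0$ and $\partial\db+\db\partial=0$.
\end{proof}

\begin{coro}\label{c:kernel}
The inclusion $(\Ker\partial,\db)\subset(B,\db)$ is a quasi-isomorphism.
\end{coro}

\begin{proof}
Let $\Delta$ be the common Laplacian. It commutes with $\partial$, $\db$ and
$\db^{\,*}$, and its kernel is annihilated by all three. Thus
$$
B=\Ker\Delta\oplus\Img\Delta,\qquad
\Ker\partial=\Ker\Delta\oplus(\Ker\partial\cap\Img\Delta).
$$
The operator $\db^{\,*}\Delta^{-1}$ is a contracting homotopy of
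$(\Img\Delta,\db)$. It anticommutes with $\partial$, so it also contracts
$\Ker\partial\cap\Img\Delta$.
\end{proof}

We now return to complex coefficients. The corollary remains valid.

\section{The Novikov complex of a matroid}\label{s:novikov}

We keep the real vector $\beta$ and the sets $P,N,Z$. Introduce anticommuting
symbols $f_F$ of degree one, for $F\in N$, and write
$f_\tau=\prod_{F\in\tau}f_F$.

\begin{defi}\label{d:novikov}
The \emph{Novikov complex} of $M$ in the direction $\beta$ is
$$
\NN(\beta)=\bigoplus_{\tau\subset N}f_\tau\,O(M_\tau),\qquad
\delta=\sum_{F\in N}f_F\cdot\ ,
$$
where $\tau$ runs over the chains contained in $N$. Here $f_F\cdot f_\tau a$
is $f_Ff_\tau$ times the restriction of $a$ if $\tau\cup\{F\}$ is a chain,
and is zero otherwise. The symbols $f_F$ anticommute with the
$\omega_\alpha$. We give $f_\tau O^p(M_\tau)$ the bidegree $(p,|\tau|)$.

For a flat connection $\rho$ on $W$, the \emph{twisted Novikov complex} is
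$$
\NN(\beta,\rho)=\big(\NN(\beta)\otimes W,\ \delta+\omega_\rho\big),
$$
with the total grading. If $\dim W<\infty$, its Betti numbers are the
\emph{twisted Novikov Betti numbers} $\wh b^{\,\rho}_k(\beta)$.
\end{defi}

\begin{rema}
The name comes from the realizable case. There $O(M_\tau)$ is the cohomology
of a punctured neighbourhood of the stratum $\tau$ in the wonderful
compactification of the complement $X$. If $l_i$ are the equations of the
hyperplanes, then $N$ indexes the boundary divisors along which
$\prod|l_i|^{\beta_i}$ tends to infinity. So $\NN(\beta)$ is a
Mayer--Vietoris complex for $X$ relative to infinity in the direction
$\beta$. This picture is not used in the proofs.
\end{rema}

The terms with $\tau\neq\varnothing$ form a subcomplex $\NN_+(\beta,\rho)$,
and we have an exact sequence
\begin{equation}\label{f:exact}
0\longrightarrow\NN_+(\beta,\rho)\longrightarrow\NN(\beta,\rho)
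\longrightarrow\big(O(M)\otimes W,\omega_\rho\big)\longrightarrow0 .
\end{equation}

\begin{lemm}\label{l:component}
Let $\tau\subset N$ be a non-empty chain. Then $M_\tau$ has a connected
component $C$ which is a connected proper flat of $M$ with $\beta_C<0$.
\end{lemm}

\begin{proof}
Let $F_1$ be the least element of $\tau$. The components $C$ of $M|F_1$ are
components of $M_\tau$, and they are connected proper flats of $M$. The sum
of the numbers $\beta_C$ is $\beta_{F_1}<0$.
\end{proof}

\begin{prop}\label{p:nonres}
Assume that $\rho_C$ is invertible for every connected proper flat $C$ with
$\beta_C<0$. Then the map
$\NN(\beta,\rho)\to(O(M)\otimes W,\omega_\rho)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Filter $\NN_+(\beta,\rho)$ by $|\tau|$. Up to shift, the graded complex is
the direct sum of the complexes $(O(M_\tau)\otimes W,\omega_\rho)$ with
$\tau\neq\varnothing$. They are acyclic by Lemmas \ref{l:component} and
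\ref{l:homotopy}.
\end{proof}

\section{Comparing the Novikov complex with the Leray model}\label{s:compare}

For a flat connection $\rho$ on $W$, define operators on $B\otimes W$ by
\begin{gather*}
G_Z=\sum_{F\in Z}G_F,\qquad
\theta_\rho=\sum_{F\notin N}R_F\otimes\rho_F+\sum_{F\in N}G_F\otimes\rho_F,\\
D_\rho=\db+G_Z+\theta_\rho .
\end{gather*}

\begin{prop}\label{p:compare}
We have $D_\rho^2=0$. There is a linear map $\Psi:\NN(\beta)\to B$ of degree
zero such that, for every flat connection $\rho$, the map
$$
\Psi\otimes\Id:\NN(\beta,\rho)\longrightarrow(B\otimes W,D_\rho)
$$
is a quasi-isomorphism.
\end{prop}

\begin{proof}
Let $\wi B$ be the graded-commutative algebra generated by all $x_F$, $e_F$
and by the $f_F$ with $F\in N$, modulo the $x(\alpha)$ and the monomials
whose support is not a chain. It is finite-dimensional, and
$$
\wi B=\bigoplus_{\tau\subset N}f_\tau B(\tau).
$$
On $\wi B\otimes W$ consider the differential
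$$
\wi D=\sum_Fx_F\frac{\partial}{\partial e_F}+\sum_{F\in N}f_F
+\sum_Fe_F\otimes\rho_F .
$$
Its square is zero because the last sum is the image of $\omega_\rho$, and
is closed for the first. For a monomial, let $j$, $u$, $v$ be its degrees in
the variables $x$, $e$, $f$ respectively. The relations of $\wi B$ are
homogeneous for all three degrees.

\smallskip
\emph{Step 1.} The maps $O(M_\tau)\to B(\tau)$ define a map of complexes
$\NN(\beta,\rho)\to(\wi B\otimes W,\wi D)$. The first sum in $\wi D$
preserves $j+u+v$, and the other two raise it. Filter by this degree. The
graded map is the direct sum of the quasi-isomorphisms of Lemma
\ref{l:local}, tensored with $W$. So our map is a quasi-isomorphism.

\smallskip
\emph{Step 2.} The operator
$$
U=\sum_{F\in N}x_F\frac{\partial}{\partial e_F}\frac{\partial}{\partial f_F}
$$
does not shrink supports, so it is defined on $\wi B$. It is nilpotent and
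has total degree zero. It commutes with all $x_F\,\partial/\partial e_F$ and
$x_F\,\partial/\partial f_F$, and with $e_F$ for $F\notin N$. For $F\in N$
we have
$$
[U,f_F]=x_F\frac{\partial}{\partial e_F},\qquad
[U,e_F]=-x_F\frac{\partial}{\partial f_F}.
$$
Hence the differential $D'=\exp(-U)\,\wi D\exp(U)$ is equal to
$$
\sum_{F\notin N}\Big(x_F\frac{\partial}{\partial e_F}+e_F\otimes\rho_F\Big)
+\sum_{F\in N}\Big(f_F+e_F\otimes\rho_F
+x_F\frac{\partial}{\partial f_F}\otimes\rho_F\Big).
$$

\emph{Step 3.} Let $I\subset\wi B$ be the ideal generated by the $e_F$ with
$F\in N$. The operator $D'$ contains no derivative with respect to these
variables, so it preserves $I\otimes W$. Identify $\wi B/I$ with $B$ by
renaming $f_F$ as $e_F$. Then $D'$ induces $D_\rho$ on the quotient. In
particular $D_\rho^2=0$.

We claim that $I\otimes W$ is acyclic. The term $\sum f_F$ preserves $2j+u$,
and all the other terms of $D'$ raise it. So it suffices to prove that $I$ is
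acyclic for $\sum f_F$. This complex is the direct sum of the subcomplexes
$$
\bigoplus_\tau A_{\sigma\cup\tau}\,e_\sigma f_\tau,
$$
taken over the chains $\sigma$ that meet $N$; here $\tau\subset N$ is such
that $\sigma\cup\tau$ is a chain. Pick $F\in\sigma\cap N$. Removing $F$ from
$\tau$ does not change $\sigma\cup\tau$. So $\partial/\partial f_F$ is
defined on this subcomplex, and it is a contracting homotopy.

We take for $\Psi$ the composition of the map of Step 1, the automorphism
$\exp(-U)$, and the projection onto $\wi B/I$.
\end{proof}

We can now prove the invariance theorem.

\begin{theo}\label{t:invariance}
Let $\beta\in V$ be real, let $\rho$ be a flat connection on $W$, and let
$t\in\End W$ commute with all $\rho_i$. Then the complexes
$$
\NN(\beta,\rho)\qquad\text{and}\qquad\NN(\beta,\rho+t\beta)
$$
are joined by a sequence of quasi-isomorphisms. Each of them has the form
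$\varphi\otimes\Id_W$, where $\varphi$ is a linear map between
finite-dimensional graded spaces.
\end{theo}

\begin{proof}
By \eqref{f:operators} we have
$$
D_{\rho+t\beta}=D_\rho+\partial\otimes t .
$$
The operator $\partial$ anticommutes with $\db$ by \eqref{f:anti}. It
anticommutes with $G_Z$ because it does not involve the flats of $Z$. It
anticommutes with $\theta_\rho$ because both involve only the $R_F$ with
$F\notin N$ and the $G_F$ with $F\in N$. Hence $K=\Ker\partial\otimes W$ is a
subcomplex of $(B\otimes W,D_{\rho+t\beta})$, and its differential is the
restriction of $D_\rho$, which does not depend on $t$.

Let us show that the inclusion of $K$ is a quasi-isomorphism. On
$A^j_\sigma e_\sigma$ define two degrees
$$
p=j+|\sigma\setminus N|,\qquad z=|\sigma\cap Z| .
$$
The operator $\partial$ raises $p$ by one and preserves $z$. So $K$ is graded
by $p$ and $z$. The operators $\db$ and $G_Z$ preserve $p$, whereas
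$\theta_{\rho+t\beta}$ raises it by one. Filtering by $p$, we may therefore
replace the differential by $\db+G_Z$. Next, $\db$ preserves $z$ and $G_Z$
lowers it by one. Filtering by $z$, we may replace the differential by $\db$.
For $\db$ the assertion is Corollary \ref{c:kernel}.

Using this for $t$ and for $0$, together with Proposition \ref{p:compare},
we obtain quasi-isomorphisms
$$
\NN(\beta,\rho+t\beta)\to(B\otimes W,D_{\rho+t\beta})\leftarrow K
\to(B\otimes W,D_\rho)\leftarrow\NN(\beta,\rho).\qedhere
$$
\end{proof}

For $\alpha\in V$ put
$$
V(\alpha)=\{\gamma\in V\mid\gamma_F=0\text{ for all }F
\text{ with }\alpha_F=0\}.
$$
This is a subspace defined over $\qq$.

\begin{coro}\label{c:constant}
Let $\dim W<\infty$ and let $\beta\in V$ be real. Then
$\wh b_k^{\,\rho+\gamma}(\beta)=\wh b_k^{\,\rho}(\beta)$ for every $k$ and
every $\gamma\in V(\beta)$.
\end{coro}

\begin{proof}
The function $\gamma\mapsto\wh b_k^{\,\rho+\gamma}(\beta)$ is constant on a
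dense Zariski open subset $\Omega$ of $V(\beta)$. Consider the real vectors
$\beta'$ such that $\beta'_F$ has the same sign as $\beta_F$, zero included,
for all $F$. They form a non-empty open subset of the real form of
$V(\beta)$, so they are Zariski dense in $V(\beta)$. For all of them
$\NN(\beta')=\NN(\beta)$.

Given $\gamma\in V(\beta)$, choose such a $\beta'$ with
$\gamma+\beta'\in\Omega$. Theorem \ref{t:invariance}, applied to $\beta'$ and
$\rho+\gamma$ with $t=\Id$, gives
$\wh b_k^{\,\rho+\gamma}(\beta)=\wh b_k^{\,\rho+\gamma+\beta'}(\beta)$. So
the function takes its generic value at every point.
\end{proof}

\section{The jump loci}\label{s:jump}

From now on $\rho$ is a flat connection on a finite-dimensional space $W$.
The \emph{twisted resonance varieties} are the Zariski closed sets
$$
\RR^k_s(M,\rho)=\{\alpha\in V\mid b_k(\rho+\alpha)\geq s\}.
$$
For $\alpha\in V$ let $Z_\rho(\alpha)$ be the set of connected proper flats
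$C$ such that $-\alpha_C$ is an eigenvalue of $\rho_C$. Put
$$
V_\rho(\alpha)=\{\alpha'\in V\mid\alpha'_C=\alpha_C
\text{ for all }C\in Z_\rho(\alpha)\}.
$$
Only finitely many affine subspaces arise in this way, and their directions
are defined over $\qq$.

\begin{theo}\label{t:linear}
Let $M$ be any loopless matroid.
\begin{enumerate}
\item If $\alpha'\in V_\rho(\alpha)$ and $Z_\rho(\alpha')=Z_\rho(\alpha)$,
then $b_k(\rho+\alpha')=b_k(\rho+\alpha)$ for every $k$.
\item Every irreducible component of $\RR^k_s(M,\rho)$ is one of the affine
subspaces $V_\rho(\alpha)$.
\item For trivial coefficients, $b_k(\alpha)$ depends only on the set of
connected proper flats $C$ with $\alpha_C=0$. Each $\RR^k_s(M)$ is a finite
union of rational linear subspaces defined by equations $\alpha_C=0$.
\end{enumerate}
\end{theo}

\begin{proof}
(1) Let $V'$ be the direction of $V_\rho(\alpha)$. Choose a real
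$\beta\in V'$ such that $\beta_F=0$ only for those $F$ whose equation holds
on all of $V'$. Then $V'\subset V(\beta)$. A connected proper flat with
$\beta_C<0$ does not belong to $Z_\rho(\alpha)=Z_\rho(\alpha')$. So
Proposition \ref{p:nonres} applies both to $\rho+\alpha$ and to
$\rho+\alpha'$. Since $\alpha'-\alpha\in V(\beta)$, Corollary
\ref{c:constant} gives
$$
b_k(\rho+\alpha')=\wh b_k^{\,\rho+\alpha'}(\beta)
=\wh b_k^{\,\rho+\alpha}(\beta)=b_k(\rho+\alpha).
$$

(2) The points $\alpha'\in V_\rho(\alpha)$ with
$Z_\rho(\alpha')=Z_\rho(\alpha)$ form a Zariski open subset of
$V_\rho(\alpha)$. It contains $\alpha$, so it is dense. By (1), if the closed
set $\RR^k_s(M,\rho)$ contains $\alpha$, then it contains $V_\rho(\alpha)$.
It is therefore the union of finitely many of these subspaces.

(3) This is the case $W=\cc$, $\rho=0$.
\end{proof}

\begin{rema}
The theorem covers the full Orlik--Solomon algebra too, since
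$\OS(M)\approx O(M')$, where $M'$ is $M$ with a coloop added. In that case
$\alpha$ ranges over $\cc^E$, and the possible equations are $\alpha_E=0$ and
$\alpha_C=0$ for connected flats $C$. Assertion (3) holds over any field of
characteristic zero, because the complexes are defined over $\qq$.
\end{rema}

The jump loci do not see embedded components, but Theorem
\ref{t:invariance} does. Let $S$ be the ring of polynomial functions on $V$,
and let $z_i\in S$ be the coordinate functions. The endomorphisms
$\rho_i+z_i$ form a flat connection $\rho+z$ on $W\otimes S$. Put
$$
\mathcal K=\big(O(M)\otimes W\otimes S,\ \omega_{\rho+z}\big).
$$
For $\rho=0$ the homology modules of $\Hom_S(\mathcal K,S)$ are the Koszul
modules of $O(M)$, also called its infinitesimal Alexander invariants.

\begin{theo}\label{t:primes}
Let $\mathfrak p$ be an associated prime of one of the $S$-modules
$H^k(\mathcal K)$ or $H_k(\Hom_S(\mathcal K,S))$. Then the zero set $Y$ of
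$\mathfrak p$ is one of the affine subspaces $V_\rho(\alpha)$.
\end{theo}

\begin{proof}
Let $Z_Y$ be the set of connected proper flats $C$ with
$\det(\rho_C+z_C)\in\mathfrak p$. Choose $\alpha\in Y$ with
$Z_\rho(\alpha)=Z_Y$; a general point will do. Since $Y$ is irreducible, the
functions $z_C$ with $C\in Z_Y$ are constant on $Y$. Hence
$Y\subset V_\rho(\alpha)$. The direction of $V_\rho(\alpha)$ is spanned by
real vectors. So it suffices to show that $Y$ is invariant under translation
by $\cc\beta$ for each real vector $\beta\neq0$ in this direction.

If $C$ is a connected proper flat with $\beta_C<0$, then $C\notin Z_Y$, and
$\rho_C+z_C$ is invertible on $W\otimes S_{\mathfrak p}$. By Proposition
\ref{p:nonres}, the map $\NN(\beta,\rho+z)\to\mathcal K$ becomes a
quasi-isomorphism after localization at $\mathfrak p$.

Choose a linear form $t\in S$ with $t(\beta)=1$. Let $S'\subset S$ be the
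subalgebra generated by the linear forms that vanish at $\beta$. Then
$S=S'[t]$, and $z=z'+t\beta$ with $z'_i\in S'$. By Theorem
\ref{t:invariance}, the complex $\NN(\beta,\rho+z)$ is quasi-isomorphic over
$S$ to $\NN(\beta,\rho+z')$. The latter is obtained from a complex over $S'$
by extension of scalars.

All these are bounded complexes of finitely generated free modules, so the
quasi-isomorphisms are homotopy equivalences and can be dualized. Thus in
both cases $\mathfrak p$ is an associated prime of $Q\otimes_{S'}S'[t]$ for
some finitely generated $S'$-module $Q$. Such a prime has the form
$\mathfrak q\,S'[t]$, with $\mathfrak q$ a prime of $S'$. Its zero set is
invariant under translation by $\cc\beta$.
\end{proof}

\section{Novikov Betti numbers and the Hodge decomposition}\label{s:hodge}

For real $\beta$ the differential $\delta$ of $\NN(\beta)$ has bidegree
$(0,1)$. Let $h^{p,q}(\beta)$ be the dimension of its cohomology in bidegree
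$(p,q)$. It is computed from the restriction maps between the spaces
$O^p(M_\tau)$, and depends only on the set $N$ of negative flats.

For any $\alpha\in V$ there is a real $\beta\in V$ such that $\beta_F=0$ if
and only if $\alpha_F=0$. One can take the real part of $c\alpha$, for a
general $c\in\cc$. We call such a $\beta$ a \emph{real companion} of $\alpha$.

\begin{theo}\label{t:hodge}
Let $\alpha\in V$ and let $\beta$ be any real companion of $\alpha$. Then
$$
b_k(\alpha)=\wh b^{\,0}_k(\beta)=\sum_{p+q=k}h^{p,q}(\beta).
$$
\end{theo}

\begin{proof}
If $\beta_C<0$ then $\alpha_C\neq0$. So
$b_k(\alpha)=\wh b_k^{\,\alpha}(\beta)$ by Proposition \ref{p:nonres}. As
$\alpha\in V(\beta)$, Corollary \ref{c:constant} gives
$\wh b_k^{\,\alpha}(\beta)=\wh b_k^{\,0}(\beta)$.
\end{proof}

If $M$ is realized by an arrangement with complement $X$, then $b_k(\beta)$
is the Novikov Betti number of $(X,\beta)$ by \cite[\S\S6, 9]{KP}. So the
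numbers $\wh b^{\,0}_k(\beta)$ extend the usual Novikov Betti numbers to all
matroids, and Theorem \ref{t:hodge} extends the formula of \cite{KP} for
them.

The part of $\NN(\beta)$ with $p=0$ is the augmented cochain complex of the
order complex $|N|$ of the poset of negative flats. This gives a purely
topological source of resonance in every degree.

\begin{coro}
For every real companion $\beta$ of $\alpha$ we have
$$
b_k(\alpha)\geq\dim\wi H^{k-1}\big(|N|,\cc\big).
$$
\end{coro}

\begin{exam}
Let $M$ be simple of rank two with $m$ elements, and let $\beta$ have $b\geq1$
negative coordinates. Then $h^{0,1}=b-1$, $h^{1,0}=m-1-b$, and the other
numbers vanish. The two summands change when $\beta$ crosses a wall, but
their sum is always $m-2$.
\end{exam}

\begin{exam}
Let $M$ be simple and let $\beta\neq0$ be real. Let $c$ be the number of
connected components of $|N|$. By Lemma \ref{l:local}, the restriction of
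$\omega_\gamma$ to $O(M_{\{F\}})$ vanishes exactly when $\gamma_{F'}=0$ for
all $F'$ comparable with $F$. Therefore
$$
b_1(\beta)=c-1+\dim\{\gamma\in V\mid\gamma_{F'}=0
\text{ for all }F'\text{ comparable with some }F\in N\}.
$$
This may be compared with the descriptions of resonance in degree one in
\cite{LY} and \cite{FY}.
\end{exam}

\section{Massey products}\label{s:massey}

Let $\alpha\in V$, and consider the formal deformation
$$
\mathcal C=\big(O(M)\otimes W[[t]],\ \omega_\rho+t\omega_\alpha\big).
$$
Multiplication by $t$ gives an exact couple, and hence a spectral sequence
$E_r^*$ with $E_1^*=H^*(O(M)\otimes W,\omega_\rho)$. This is the deformation
spectral sequence of \cite[\S3]{KP}. It is shown there that $d_r(x)$ is the
Massey product $\langle\alpha,\dots,\alpha,x\rangle$, with $r$ entries equal
to $\alpha$. The differential $d_r:E_r^k\to E_r^{k+1}$ is non-zero exactly
when $H^{k+1}(\mathcal C)$ has a direct summand $\cc[[t]]/(t^r)$.

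Let $m$ be the largest size of a Jordan block with eigenvalue $0$ in the
residues $\rho_C$, where $C$ runs over the connected proper flats with
$\alpha_C\neq0$. Put $m=0$ if all these residues are invertible.

\begin{theo}\label{t:massey}
The torsion submodule of $H^j(\mathcal C)$ is annihilated by $t^{mj}$. Hence
$d_r:E_r^k\to E_r^{k+1}$ vanishes for $r>m(k+1)$. In particular, if $m=0$
then all the Massey products vanish.
\end{theo}

\begin{proof}
Let $\beta$ be a real companion of $\alpha$. We use the exact sequence
\eqref{f:exact} for the connection $\rho+t\alpha$ on $W[[t]]$, and denote its
first two terms by $\NN_+$ and $\NN$. By Corollary \ref{c:constant}, the
Betti numbers of $\NN$ at $t=0$ are the same as over $\cc((t))$. So
$H^*(\NN)$ is a free $\cc[[t]]$-module.

Let $\tau\subset N$ be a non-empty chain, and take $C$ as in Lemma
\ref{l:component}. Then $\alpha_C\neq0$. By Lemma \ref{l:homotopy}, the
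operator $\rho_C$ commutes with the differential of
$O(M_\tau)\otimes W[[t]]$, and acts on the cohomology of this complex as
$-t\alpha_C$. If $\mu$ is the minimal polynomial of $\rho_C$, then
$\mu(-t\alpha_C)$ annihilates this cohomology. But $\mu(-t\alpha_C)$ is a unit
times $t^{m'}$ with $m'\leq m$. So the cohomology is annihilated by $t^m$. In
degree zero it vanishes, being a torsion submodule of a free module.

Filter $\NN_+$ by $|\tau|$. By the above, only the terms with
$1\leq|\tau|\leq j$ contribute to $H^{j+1}(\NN_+)$, and so $t^{mj}$
annihilates this module. In the exact sequence
$$
H^j(\NN_+)\longrightarrow H^j(\NN)\longrightarrow H^j(\mathcal C)
\longrightarrow H^{j+1}(\NN_+)
$$
the first map goes from a torsion module to a free one, so it is zero. Thus
the kernel of the last map is free, and the torsion of $H^j(\mathcal C)$
embeds into $H^{j+1}(\NN_+)$.
\end{proof}

When the residues are semi-simple, the bound is $r\leq k+1$. This is the
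counterpart for matroids of the monodromy theorem of N.~Budur, Y.~Liu and
B.~Wang \cite{BLW} for smooth quasi-projective varieties.

\end{document}
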